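# A decomposition theorem for character varieties of projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of the Beauville–Bogomolov decomposition for moduli of local systems. Let $N$ be the normalisation of any irreducible component of the character variety of a smooth complex projective variety. Then a finite cover of $N$, étale in codimension one, is the product of a flat factor and of factors with simply connected smooth locus and holonomy $\mathrm{Sp}(d_i)$. The splitting is isometric, and algebraic for both the Betti and Dolbeault structures. No assumption is made on the singularities.

## Introduction

Let $X$ be a smooth connected complex projective variety and $G$ a complex reductive group. Simpson [Si2] identified the character variety $M_B(X,G)$ homeomorphically with the moduli space $M_{\mathrm{Dol}}(X,G)$ of Higgs bundles. By work of Hitchin [Hi] and Fujiki [Fu], these two complex structures belong to a hyperkähler metric on a dense open subset of each component. We determine how the holonomy of this metric is reflected in the two algebraic varieties.

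The model is the theorem of Bogomolov and Beauville [Be]: a compact hyperkähler manifold is finitely covered by a product of a torus and simply connected manifolds with holonomy $\mathrm{Sp}(d_i)$. Singularities make the metric incomplete, so the splitting theorems of de Rham and Cheeger–Gromoll no longer apply. For singular projective varieties, the problem was solved by Druel [Dr], Greb–Guenancia–Kebekus [GGK] and Höring–Peternell [HP]. Odaka [Od, Theorem 4.5] has a product theorem for conical symplectic varieties. Character varieties are in general singular, non-compact and not conical, so none of these results covers them.

We show (Theorem 5.1 and Corollary 6.1) that each normalised component has a finite cover, étale in codimension one, of the form
$$N_0\times N_1\times\dots\times N_k .$$
Here $N_0$ is $(\mathbb C^*)^{2d_0}$ on the Betti side and the cotangent bundle of an abelian variety on the Dolbeault side. The other factors have simply connected smooth loci and holonomy $\mathrm{Sp}(d_i)$. In particular, the smooth locus of the normalised component has virtually abelian fundamental group.

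The same holds for every $\mathbb C^*$-stable subvariety which is algebraic in both structures, such as the cohomology jump loci studied by Arapura [Ar]. We also deduce that Hitchin's metric has full holonomy for every simple group in genus at least $3$ (Corollary 6.2). Baraglia [Ba, §7] proved this for the smooth moduli spaces of fixed determinant and coprime rank and degree.

As in [Dr] and [HP], the main task is to show that the leaves of the holonomy foliations are algebraic. We do this using the Hitchin fibration. Section 1 introduces the spaces considered, and Section 2 describes their Hitchin fibrations. In Section 3, a Liouville theorem shows that the fixed part of the fibration gives parallel vector fields. In Section 4, we deduce that the holonomy summands cut out abelian subvarieties of the Hitchin fibres, whose moduli provide algebraic first integrals. Section 5 constructs the product, and Section 6 applies this to character varieties.

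Dimensions are complex unless stated otherwise. The letter $c$ denotes a positive constant which may change from line to line. We identify holomorphic vector fields with the real fields generating their flows.

## 1. Hodge varieties

Fix a smooth projective curve $C$ of genus at least $2$. Let $\mathcal M$ be the space of semisimple local systems of rank $r$ on $C$, or equivalently of polystable Higgs bundles $(E,\theta)$ of degree $0$. It underlies an affine variety $\mathcal M_B$ and a quasi-projective variety $\mathcal M_{\mathrm{Dol}}$. We use the following facts.

**(M1)** ([Hi], [Si2]) The ranks and multiplicities of the irreducible summands stratify $\mathcal M$, algebraically for both structures. Each stratum is locally a product of moduli spaces of stable objects. It is a real analytic hyperkähler manifold $(g,I,J,K)$, with $I$ the Dolbeault structure and $J$ the Betti structure. The form $\Omega=\omega_J+i\omega_K$ is algebraic for $I$.

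**(M2)** ([Hi]) The action $\theta\mapsto t\theta$ of $\mathbb C^*$ multiplies $\Omega$ by $t$, and the circle acts isometrically. The function $f=\frac12\|\theta\|^2_{L^2}$ is continuous, and on each stratum $\nabla f$ generates the action of $\mathbb R_{>0}$. Since $\nabla f$ is the harmonic projection of the variation $(0,\theta)$,
$$|\nabla f|^2\le 2f. \tag{1}$$

**(M3)** ([Si2], [La]) The Hitchin map $\chi=(\operatorname{tr}\theta^m)_{1\le m\le r}$ is proper, and $\chi^{-1}(0)$ is $\Omega$-isotropic in every stratum.

**(M4)** ([Qu]; see [Fan, §5] for the behaviour at singular points) There is an algebraic line bundle $\mathcal L$ on $\mathcal M_{\mathrm{Dol}}$ with a continuous Hermitian metric, smooth on the strata, whose curvature is a fixed positive multiple of $\omega_I$. It is the determinant line bundle, with Quillen's metric multiplied by $e^{-cf}$.

Write $a_j$ for the linear coordinates of $\chi$ and $m_j$ for their weights, and set $\rho=\sum_j|a_j|^{1/m_j}$. The maximum principle argument of [Si1, Lemma 2.7] gives $\sup_C|\theta|\le c(1+\rho)$. The variation of $\operatorname{tr}\theta^m$ is $m\operatorname{tr}(\theta^{m-1}\dot\theta)$, so
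$$c^{-1}\rho\le\sqrt f\le c(1+\rho),\qquad |da_j|\le c(1+\rho)^{m_j-1}. \tag{2}$$

**Definition 1.1.** A *Hodge variety* is a topological space $N$ underlying two normal irreducible complex varieties $N_B$ and $N_{\mathrm{Dol}}$, together with a map $\nu:N\to\mathcal M$. We require that $\nu$ be a finite morphism for both structures, with $\mathbb C^*$-stable image.

A closed subset of $\mathcal M^m$ or $N^m$ is *bianalytic* if it is complex analytic for both structures.

Homeomorphisms of reduced complex spaces preserve local and global irreducible components [GL, Appendix]. Thus they lift to normalisations, and the components of a bianalytic set are bianalytic.

**Lemma 1.2.** *An irreducible bianalytic set $Z$ has even dimension. If $Z\subset\mathcal M^m$, it has a dense open subset $Z^\circ$, with bianalytic complement, which is a hyperkähler submanifold of a stratum.*

*Proof.* Taking images under $\nu$, we may assume that $Z\subset\mathcal M^m$. One stratum meets $Z$ densely. Let $Z^\circ$ consist of the points of that stratum at which $Z$ is a smooth submanifold. These are the regular points for either structure, so the complement is bianalytic. The tangent spaces of $Z^\circ$ are stable under $I$ and $J$, so they are quaternionic. ∎

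In particular, a proper bianalytic subset of $Z$ has codimension at least $2$.

For a Hodge variety, set $N^\circ=\nu^{-1}(\nu(N)^\circ)$. The branch locus of $N^\circ\to\nu(N)^\circ$ is determined by the cardinalities of the fibres, so its closure is bianalytic. By purity it is a divisor, and hence empty. Thus $N^\circ$ is a hyperkähler manifold, and its complement $\Sigma$ has codimension at least $2$.

We pull back $f$, $\rho$, $\chi$ and $\mathcal L$ to $N$. The action lifts to $N$ after replacing $\mathbb C^*$ by a finite cover.

A connected finite étale cover of $N^\circ$ extends by normalisation in each structure. The two extensions are homeomorphic, since each is the topological completion of the same branched cover. The result is again a Hodge variety, which we call a *finite cover* of $N$.

**Lemma 1.3.** *Let $Y\subset N^m_{\mathrm{Dol}}$ be an irreducible subvariety of dimension $n$, containing an $n$-dimensional hyperkähler submanifold of $(N^\circ)^m$. Then $Y$ is bianalytic.*

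*Proof.* Since $Y$ is a component of $\nu^{-1}\nu(Y)$, we may replace it by its image in $\mathcal M^m$. Let $Y'$ be its regular locus in the stratum which it meets densely. This is a connected real analytic manifold, so analytic continuation makes it $J$-complex.

The closed set $Y\setminus Y'$ is a finite union of submanifolds of strata, of real dimension at most $2n-2$. By Shiffman's theorem [Sh], an analytic set of pure dimension $n$ extends across a closed set of zero $(2n-1)$-dimensional Hausdorff measure. Hence $Y=\overline{Y'}$ is $J$-analytic. ∎

**Lemma 1.4.** *A holomorphic function on $N_B$ is regular if and only if it is $O(e^{c\sqrt f})$ for some $c$.*

*Proof.* On a normal affine variety, the regular functions are the holomorphic functions of polynomial growth. Let $t_l$ be trace functions generating $\mathcal O(\mathcal M_B)$, and set $\tau=\log(2+\sum|t_l|)$. It suffices to show that $\tau$ is comparable to $1+\sqrt f$.

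The flat connection differs from a unitary connection by $\theta+\theta^*$, so $\tau\le c(1+\sup|\theta|)\le c(1+\sqrt f)$.

Conversely, by the Kempf–Ness theorem and homogeneity, a semisimple representation has a conjugate in which fixed generators and their inverses have norm at most $e^{c\tau}$. Geodesic coning over a triangulation of $C$ then gives an equivariant map to $\mathrm{GL}_r/\mathrm U_r$ with Lipschitz constant at most $c\tau$. The harmonic metric minimises energy, so $f\le c\tau^2$. ∎

## 2. The Hitchin fibration

Let $N$ be a Hodge variety of dimension $2d$. In Sections 2–4, we use only its Dolbeault structure. For a holomorphic $1$-form $\eta$, define the vector field $\xi_\eta$ by $\Omega(\,\cdot\,,\xi_\eta)=\eta$.

**Lemma 2.1.** *Let $e$ be a parallel endomorphism of $TN^\circ$ commuting with $I$ and with the action. Then $\Omega(e\,\xi_{da_j},\xi_{da_l})=0$ for all $j,l$.*

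*Proof.* This function is homogeneous of weight $m_j+m_l-1$. By (2), it is $O((1+\rho)^{m_j+m_l-2})$. Evaluate it at $t\cdot x$ and let $t\to\infty$. ∎

Let $h:N\to B$ be the Stein factorisation of $\chi$. Then $B$ is a normal affine variety, contracted by the action to a point $0$. The generic part of the next result goes back to [Ar, Theorem 4.11].

**Proposition 2.2.** *Every fibre of $h$ has dimension $d$ and meets $N^\circ$. There is a non-zero homogeneous $s\in\mathcal O(B)$ such that $B^\circ=\{s\ne0\}$ is smooth, $U=h^{-1}(B^\circ)$ lies in $N^\circ$, and $U\to B^\circ$ is a torsor under an abelian scheme, with Lagrangian fibres.*

*Proof.* Lemma 2.1 with $e=1$ shows that $d\chi$ has rank at most $d$. By repeated use of Lemma 1.2, $\nu(N)$ is a finite union of hyperkähler submanifolds of strata, so (M3) gives $\dim h^{-1}(0)\le d$. Properness and the contracting action give the same bound for all fibres. Hence $B$ and all the fibres have dimension $d$.

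The normalised components of $\Sigma$ are Hodge varieties of dimension at most $2d-2$. Applying the same argument to them, we see that $h(\Sigma)$ and the fibres of $h|_\Sigma$ have dimension less than $d$.

Choose $s$ using generic smoothness. The fibres over $B^\circ$ are projective, and their tangent spaces are spanned by the commuting fields $\xi_{da_j}$. They are therefore Lagrangian tori. ∎

**Proposition 2.3.** *For $b\in B^\circ$, the image of $\pi_1(N_b)$ has finite index in $\pi_1(N^\circ)$.*

*Proof.* Take $y\in h^{-1}(0)\cap N^\circ$, and a $d$-dimensional holomorphic ball $S\subset N^\circ$ meeting $h^{-1}(0)$ only at $y$. For small $\delta$, a connected neighbourhood $S'$ of $y$ in $S$ is finite and surjective over $B_\delta=\{\rho<\delta\}$. Thus $\pi_1(S'\cap U)$ has image of finite index in $\pi_1(B_\delta\cap B^\circ)=\pi_1(B^\circ)$. Its image in $\pi_1(N^\circ)$ is trivial, because $S$ is a ball.

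The result now follows from the exact sequence
$$\pi_1(N_b)\to\pi_1(U)\to\pi_1(B^\circ)\to1$$
and the surjectivity of $\pi_1(U)\to\pi_1(N^\circ)$. ∎

**Definition 2.4.** Say that $N$ is *saturated* if $\pi_1(N_b)\to\pi_1(N^\circ)$ is surjective.

Every Hodge variety has a saturated finite cover, and finite covers of saturated Hodge varieties are saturated.

Let $H$ be the local system on $B^\circ$ with fibres $H_1(N_b,\mathbb R)$. It is the Lie algebra of the abelian scheme, so $\eta\mapsto\xi_{h^*\eta}$ identifies $T_b^*B$ with $H_b$. We use this identification throughout, writing $\xi_\gamma$ for the field associated to $\gamma\in H_b$.

Set $\lambda=\Omega(\nabla f,\,\cdot\,)$, so $d\lambda=\Omega$. A flat local section $\gamma$ of $H$, regarded as a $1$-form, is then closed:
$$\gamma=dp_\gamma,\qquad p_\gamma=\int_\gamma\lambda=\Omega(\nabla f,\xi_\gamma). \tag{3}$$

The class of $\omega_I$ polarises $H$. Averaging $\omega_I$ over translations shows that the squared Hodge norm $|\gamma|^2$ is the mean of $|\xi_\gamma|^2$ on $N_b$, for Haar measure.

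By Deligne's theorems [De, §4], $H$ is semisimple, its invariants form a constant sub-Hodge structure, and its rational sub-variations of Hodge structure come from abelian subschemes.

## 3. The fixed part

The volume form of $N^\circ$ is a constant multiple of $\Omega^d\wedge\bar\Omega^d$, and $t\in\mathbb R_{>0}$ multiplies it by $t^{2d}$. Hence, for $\Delta=\operatorname{div}\nabla$,
$$\Delta f=2d,\qquad \operatorname{vol}\{\rho<R\}=cR^{2d}. \tag{4}$$
The volume is finite by the Chern–Levine–Nirenberg inequality, since $\omega_I$ has continuous local potentials on $N$.

The next lemma adapts the usual monotonicity argument for minimal submanifolds.

**Lemma 3.1.** *Let $v\ge0$ be a locally Lipschitz subharmonic function on $U$, bounded on each set $\{\rho<R\}$.*

1. *For $R\ge1$, we have $\int_{\rho<R}|\nabla v|^2\le cR^{-2}\int_{\rho<cR}v^2$.*
2. *If $\int_{\rho<R}v=o(R^{2d})$, then $v=0$.*

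*Proof.* For $\delta>0$, the function $v_\delta=(v+\delta\log|s|)_+$ is subharmonic on $U$ and vanishes near $N\setminus U$. We may therefore integrate it by parts against functions with compact support in $N$.

This gives $\int\zeta^2|\nabla v_\delta|^2\le4\int v_\delta^2|\nabla\zeta|^2$. Take $\zeta$ to be a cut-off function of $\sqrt f/R$, so that $|\nabla\zeta|\le c/R$ by (1). The first statement follows from (2) and Fatou's lemma as $\delta\to0$.

Next take $\zeta=(T-f)_+^2$. On $\{f<T\}$, equations (1) and (4) give
$$\Delta\zeta\le4f-4d(T-f).$$
Since $\int v_\delta\Delta\zeta\ge0$, letting $\delta\to0$ yields
$$\int_{f<T}vf\ \ge\ d\,V(T),\qquad V(T):=\int v\,(T-f)_+ .$$
The left side is $TV'(T)-V(T)$, so $V(T)/T^{d+1}$ is non-decreasing. Under the hypothesis of the second statement it tends to zero, so $v=0$. ∎

**Proposition 3.2.** *If $\gamma$ is a global flat section of $H$, then $\xi_\gamma$ extends to a parallel vector field on $N^\circ$.*

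*Proof.* The Hodge norm $|\gamma|$ is constant, and every fibre has a point where $|\xi_\gamma|\le|\gamma|$. Thus (1)–(3) give $|p_\gamma|\le c(1+\rho)$. By normality, $p_\gamma$ extends to $B$ and $\xi_\gamma$ extends to $N$.

These fields commute, and they are complete because they are tangent to compact fibres. They integrate to a holomorphic action on $N$ of the abelian variety
$$A=H^0(B^\circ,H)/H^0(B^\circ,H_{\mathbb Z}),$$
preserving $h$ and $\Omega$. We will show that this action is isometric.

For $x\in U$, let $m_x:A\to U$ be the orbit map. Write
$$m_x^*\omega_I=\omega_0+dd^c\varphi_x,$$
where $\omega_0$ is translation-invariant and $\varphi_x$ has mean zero. The form $\omega_0$ is independent of $x$. By compactness of normalised $\omega_0$-plurisubharmonic functions, the $\varphi_x$ are uniformly bounded in $L^2(A)$.

They are also uniformly bounded pointwise when $\rho(x)$ is bounded. Indeed, the maps $m_x$ are then equicontinuous, so balls of a fixed radius in $A$ map into charts of $N$ on which $\omega_I$ has a bounded potential. On such a ball, $\varphi_x$ is the sum of a uniformly bounded function and a pluriharmonic function of bounded $L^2$ norm.

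Fix $a\in A$ and set $u(x)=\varphi_x(a)-\varphi_x(0)$. Then $u$ is bounded on each set $\{\rho<R\}$. On every $A$-orbit, it has mean zero and mean square at most $c$.

Choose a current $\Gamma$ on $A$ with $dd^c\Gamma=\delta_a-\delta_0$. Then $u(x)=\langle\Gamma,m_x^*\omega_I-\omega_0\rangle$, and integration along the fibres of $A\times U\to U$ gives
$$dd^cu=a^*\omega_I-\omega_I .$$
These two Kähler forms have the same volume form, so the arithmetic–geometric mean inequality gives $\Delta u\ge0$.

Apply Lemma 3.1 to $v=u_+$. We obtain $\int_{\rho<R}|\nabla v|^2\le cR^{2d-2}$. The volume form induces Haar measure on the fibres of $h$, so $\int_{\rho<R}|\xi_\gamma|^2=c|\gamma|^2R^{2d}$. Write $\bar v$ for the mean of $v$ on $A$-orbits, and let $\gamma$ run over a basis of the invariants. The Poincaré inequality on $A$, followed by Cauchy–Schwarz, gives
$$\int_{\rho<R}|v-\bar v|\le c\sum_\gamma\int_{\rho<R}|\xi_\gamma v|\le cR^{2d-1}.$$

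On a given orbit, let $\sigma$ be the measure of $\{u\le0\}$. Since $u$ has mean zero, $\bar v$ is also the mean of $u_-$, so $\bar v\le c\sqrt\sigma$. Moreover, $\sigma\bar v$ is at most the mean of $|v-\bar v|$. Hence $\int_{\rho<R}\bar v^3\le cR^{2d-1}$, and Hölder's inequality gives
$$\int_{\rho<R}v\le cR^{2d-1/3}.$$
Thus $v=0$ by Lemma 3.1. As $u$ has mean zero on orbits, $u=0$.

It follows that the holomorphic fields $\xi_\gamma$ and $I\xi_\gamma$ are both Killing. The endomorphism $\nabla\xi_\gamma$ is skew and commutes with $I$, so $I\nabla\xi_\gamma$ is symmetric. It is also skew, and therefore zero. ∎

## 4. The holonomy foliations

By the local de Rham theorem, after passing to a finite cover there is a parallel orthogonal splitting
$$TN^\circ=E_0\oplus E_1\oplus\dots\oplus E_k .$$
Here $E_0$ is flat, and the other summands are inequivalent non-trivial irreducible representations of the restricted holonomy group. Locally, $N^\circ$ is the Riemannian product of the corresponding leaves.

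Each $E_i$ is preserved by $I$ and $J$, and we write $2d_i$ for its rank. For $i\ge1$, the factor is Ricci-flat and not flat, so it is not locally symmetric. Berger's classification then shows that its holonomy is $\mathrm{Sp}(d_i)$.

The projectors $e_i$ are holomorphic. They are invariant under the circle, which is a connected group of isometries, and hence under the whole action. Passing to a further cover, we assume that $N$ is saturated.

**Proposition 4.1.** *The $e_i$ preserve the tangent spaces of the fibres of $U\to B^\circ$. They induce a decomposition $H=\bigoplus H_i$ into sub-variations of Hodge structure defined over $\mathbb Q$. The monodromy invariants lie in $H_0$.*

*Proof.* The fibres are Lagrangian, so Lemma 2.1 gives the first statement. On each fibre, $e_i$ is a holomorphic endomorphism of a trivial bundle, and hence constant. It therefore acts complex-linearly on $H_b$. The closed form $\omega_I(e_i\,\cdot\,,\,\cdot\,)$ defines a flat class on the fibres, and comparison with the polarisation shows that $e_i$ is flat on $H$.

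By Proposition 3.2, the invariants lie in $H_0$. It remains to prove rationality.

We first extend $e_i$ from $T^*B^\circ$ to $T^*B_{\mathrm{reg}}$. Let $\eta$ be a holomorphic $1$-form near $b\in B_{\mathrm{reg}}$. Then $h^*(e_i\eta)=(h^*\eta)\circ e_i$ is holomorphic near $h^{-1}(b)\cap N^\circ$. By Proposition 2.2, there is a slice in $N^\circ$ finite over a neighbourhood of $b$. Taking the trace from this slice shows that $e_i\eta$ is holomorphic at $b$.

We obtain a splitting $TB_{\mathrm{reg}}=\bigoplus F_i$. Each $F_i$ is integrable, since over $B^\circ$ its annihilator $\bigoplus_{j\ne i}H_j$ is spanned by closed forms.

Let $D$ be a divisorial component of $B\setminus B^\circ$. At a general point of $D$, some $F_i$ is not tangent to $D$, so we can choose a meridian of $D$ inside a leaf of $F_i$. In a foliation chart with transverse coordinates $z_l$, a closed form annihilating $F_i$ is $\sum c_l\,dz_l$, with the $c_l$ locally constant along leaves. Thus the monodromy $T$ of the meridian fixes $H_j$ for all $j\ne i$, and
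$$(T-1)H\subset H_i .$$
The same holds for every conjugate of $T$.

Let $\Pi\subset\pi_1(B^\circ)$ be the normal subgroup generated by meridians. It acts semisimply on $H$, so
$$H=H^\Pi\oplus\sum_T(T-1)H .$$
The local system $H^\Pi$ extends to $B_{\mathrm{reg}}$. Since $h$ is equidimensional, $N^\circ\cap h^{-1}(B_{\mathrm{reg}})$ has the same fundamental group as $N^\circ$. This group is generated by a fibre, so $H^\Pi$ is constant and lies in $H_0$.

Therefore each $H_i$ with $i\ge1$ is a sum of subspaces $(T-1)H$, while $H_0$ is the sum of $H^\Pi$ and such subspaces. All of these are rational. ∎

**Proposition 4.2.** *For each $i\ge0$, there is an algebraic morphism $\mu_i:U\to Q_i$ whose differential has kernel $E_i^\perp$ at a general point.*

*Proof.* By Proposition 4.1, $H_i$ defines an abelian scheme $\mathcal A_i$ over $B^\circ$, acting on $U$. For $x\in U$, let $m_x:\mathcal A_{i,h(x)}\to U$ be the orbit map, and set
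$$\mu_i(x)=\big(\mathcal A_{i,h(x)},\ m_x^*\mathcal L,\ m_x^*\lambda\big).$$
This is an algebraic family of abelian varieties, each with an ample line bundle and a $1$-form. Let $Q_i$ be the coarse moduli space of such triples. It is a finite quotient of a variety built from the relative Picard scheme and the Hodge bundle over a fine moduli space of polarised abelian varieties.

We show that $\mu_i$ is constant along any path $x(t)$ tangent to $E_i^\perp$. For a flat local section $\gamma$ of $H_i$, the function $p_\gamma$ is constant along $E_i^\perp$. In a product chart, $\xi_\gamma$ is thus a vector field on the $i$th factor alone. Consequently, both the complex structure on $H_i$ and the periods $p_\gamma$ are constant along the path. This identifies the abelian varieties, with their $1$-forms, with a single pair $(A',\alpha)$.

The flow of $\xi_\gamma$ also preserves $E_i^\perp$. Hence the map
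$$A'\times[0,1]\to U,\qquad(a,t)\mapsto a\cdot x(t),$$
sends $TA'$ into $E_i$ and $\partial_t$ into $E_i^\perp$. By (M4), the curvature of the pullback of $\mathcal L$ has no $dt$ component. Parallel transport in $t$ therefore identifies the bundles $m_{x(t)}^*\mathcal L$, together with their connections. So $\mu_i$ is constant along the path.

On the other hand, $\mu_i$ has countable fibres on a local leaf of $E_i$. A given triple allows only countably many values for the periods $p_\gamma$ of an integral basis, and these periods immerse the leaf of $F_i$. On each $\mathcal A_i$-orbit, $\mu_i$ is finite-to-one, because an ample line bundle is preserved by only finitely many affine automorphisms. Thus $d\mu_i$ is generically injective on $E_i$. ∎

## 5. Splitting

**Theorem 5.1.** *Every Hodge variety has a finite cover*
$$N'=N_0\times N_1\times\dots\times N_k,$$
*where the decomposition is algebraic for both the Betti and Dolbeault structures. There are open subsets $N_i^\circ\subset N_i$, with complements of codimension at least $2$, such that the metric on $\prod N_i^\circ$ is a product of hyperkähler metrics. Moreover:*

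1. *The factor $N_0$ is smooth, complete and flat. For an abelian variety $A$ of dimension $d_0$, we have $(N_0)_{\mathrm{Dol}}\cong T^*A$ and $(N_0)_B\cong(\mathbb C^*)^{2d_0}$.*
2. *For $i\ge1$, the manifold $N_i^\circ$ is simply connected with holonomy $\mathrm{Sp}(d_i)$, where $\dim N_i=2d_i$.*

*Proof.* We may assume that $N$ is as in Section 4.

*Step 1: extending a local product chart.* Take a general point $o\in U$, with local leaves $P_i$ through $o$ and product chart $\Phi:\prod P_i\to U$. By Proposition 4.2, $P_i$ is cut out near $o$ by the algebraic equations $\mu_j=\mu_j(o)$, for $j\ne i$. The graph of $\Phi$ is cut out by these equations on each $x_i$, together with $\mu_i(z)=\mu_i(x_i)$.

Take Zariski closures in the Dolbeault structure. The closure $L_i$ of $P_i$ is then irreducible of dimension $2d_i$, and the closure
$$Z\subset\Big(\prod L_i\Big)\times N$$
of the graph is irreducible of dimension $2d$. By Lemma 1.3, these sets are bianalytic.

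Let $L_i^\circ$ be the regular locus of $L_i\cap N^\circ$, and let $Z^\circ$ be the regular locus of $Z\cap(\prod L_i^\circ\times N^\circ)$. Their complements are bianalytic, so have codimension at least $2$.

Write $p$ and $q$ for the projections of $Z$ to $\prod L_i$ and to $N$. The flow of $\nabla f$ preserves each $E_i$, so $f\circ\Phi$ is a sum of functions of the separate variables. On the graph, we therefore have
$$p^*g=q^*g,\qquad f(z)=\sum_{i=0}^k f(x_i)-kf(o). \tag{5}$$
By analytic continuation these identities hold on $Z^\circ$, and by continuity the second holds on $Z$.

Since $f$ is proper and non-negative, (5) shows that $p$ and $q$ are proper. Their fibres are compact analytic subsets of the affine variety $N_B^{k+2}$, so $p$ and $q$ are finite. Since $p^*g+q^*g$ is positive definite, (5) also shows that both are étale on $Z^\circ$.

By purity, the normalisation of $Z$ is étale over $N^\circ$ and over $\prod L_i^\circ$. The latter cover is dominated by a product of connected finite étale covers $N_i^\circ\to L_i^\circ$. Let $N_i$ be the normalisation of $L_i$ in $N_i^\circ$.

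Then $N'=\prod N_i$ is a finite cover of $N$. The decomposition is isometric, algebraic for the Dolbeault structure and holomorphic for the Betti structure. Note that $N'$ is again saturated.

*Step 2: fundamental groups.* For a general Hitchin fibre $F$ of $N'$, the map $\pi_1(F)\to\prod\pi_1(N_i^\circ)$ is surjective. Thus each $\pi_1(N_i^\circ)$ is finitely generated and abelian.

The surjection $H_1(F,\mathbb R)\to H_1(N_i^\circ,\mathbb R)$ is invariant under monodromy. By semisimplicity, it remains surjective on the invariants. These lie in $H_0$ by Proposition 4.1, and the corresponding subtorus of $F$ projects to a point of $N_i$ when $i\ge1$.

Hence $\pi_1(N_i^\circ)$ is finite for $i\ge1$. Replacing these factors by their universal covers gives statement 2.

*Step 3: the Betti structure.* Fix a base point of $N'$, and let $r_i:N'\to N'$ be the projection onto the copy of $N_i$ through it. By (5), $f\circ r_i\le f+c$. Lemma 1.4 then shows that $r_i$ pulls back regular functions on $N'_B$ to regular functions. Thus the $r_i$ are algebraic, and so is the decomposition of $N'_B$.

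*Step 4: the flat factor.* The bundle $E_0|_F$ is a sum of flat unitary line bundles. It is also a summand of $TN'|_F$, which is an extension of trivial bundles. Each of the line bundles therefore has a non-zero map to $\mathcal O_F$, and so is trivial. Since $N'$ is saturated, $N_0^\circ$ has a global parallel frame.

By normality, the parallel fields extend to $(N_0)_{\mathrm{Dol}}$. Almost every trajectory of such a field stays in $N_0^\circ$, and by (1) the function $\sqrt f$ changes at bounded speed along it. By continuity, the same bound holds on every trajectory, so the fields are complete.

We obtain an action of $\mathbb C^{2d_0}$ with an open orbit $O\supset N_0^\circ$. This orbit is a complete flat homogeneous manifold, on which $\sqrt f$ is Lipschitz. The sublevel sets of $f$ have finite volume, so they are bounded in $O$. Thus $O$ is closed, and $N_0=O=\mathbb C^{2d_0}/\Lambda$.

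The map $F\to N_0$ is affine, with image a Lagrangian abelian subvariety $A$, and $\pi_1(F)$ surjects onto $\Lambda$. Hence $\Lambda$ is a lattice in $\operatorname{Lie}A$, and $N_0=A\times W$ for $W=(\operatorname{Lie}A)^\perp$.

The circle acts isometrically and fixes the minima of $f$. Its linear part is trivial on $\operatorname{Lie}A$, and has weight $1$ on $W$ because $\Omega$ has weight $1$. For a suitable origin, the action therefore scales $W$, and $f=\frac12|w|^2+\text{const}$. Białynicki-Birula's theorem identifies $(N_0)_{\mathrm{Dol}}$ algebraically with the normal bundle $T^*A$ of the fixed locus.

Finally, $\operatorname{Lie}A$ is totally real for $J$, so $(N_0)_B$ is biholomorphic to $(\mathbb C^*)^{2d_0}$. The holomorphic functions which are $O(e^{c|w|})$ for some $c$ are exactly the Laurent polynomials. By Lemma 1.4, this isomorphism is algebraic. ∎

## 6. Character varieties

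**Corollary 6.1.** *Let $X$ be a smooth connected complex projective variety and $G$ a complex reductive group. Let $M\subset M_B(X,G)$ be an irreducible component, or more generally an irreducible closed subvariety which is $\mathbb C^*$-stable and algebraic in $M_{\mathrm{Dol}}(X,G)$. Then the normalisation $N$ of $M$ satisfies the conclusions of Theorem 5.1. The fundamental group of its smooth locus is virtually abelian of even rank.*

*Proof.* The Lefschetz theorem gives a curve $C\to X$ inducing a surjection on fundamental groups. Passing to a suitable branched cover, we may take its genus to be at least $2$. Choose a faithful representation $G\to\mathrm{GL}_r$.

By [Si2, §9], the induced map $M_B(X,G)\to\mathcal M_B$ is finite, and corresponds under the non-abelian Hodge homeomorphisms to a morphism of Dolbeault spaces. That morphism is proper with finite fibres, so it is also finite.

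Irreducible components and normalisations agree for the two structures, and components are $\mathbb C^*$-stable. Hence $N$ is a Hodge variety, and Theorem 5.1 applies. The smooth locus of $N'$ has fundamental group $\mathbb Z^{2d_0}$. ∎

**Corollary 6.2.** *Let $C$ have genus at least $3$, and let $G$ be connected with simple Lie algebra. On every component of $M_{\mathrm{Dol}}(C,G)$, Hitchin's metric has holonomy $\mathrm{Sp}(d)$, where $2d$ is the dimension.*

*Proof.* Let $\mathcal R$ be the moduli space of stable $G$-bundles of the given topological type having only central automorphisms. We use the codimension estimates of [Fal, Theorem II.6]. These bundles have complement of codimension at least $2$ in the stack of all $G$-bundles, and $T^*\mathcal R$ has complement of codimension at least $2$ in the Higgs moduli space.

Up to finite groups, $\pi_1(N^\circ)$ and $\pi_2(N^\circ)$ therefore agree with those of a component of $\operatorname{Map}(C,BG)$, by [AB]. In degrees at most $4$, the only non-zero rational homotopy group of $BG$ is $\pi_4\otimes\mathbb Q=\mathbb Q$. Thus $\pi_1(N^\circ)$ is finite and $\pi_2(N^\circ)$ has rank $1$.

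In Theorem 5.1, it follows that $d_0=0$ and $b_2(N'^\circ)=1$. The Kähler classes of the $k$ factors are linearly independent, since their restrictions to a Hitchin fibre are. Hence $k=1$. ∎

**Remark 6.3.** The metric in Corollary 6.1 depends on the curve and on the representation of $G$. Its Levi-Civita connection does not, being the unique torsion-free connection preserving $I$ and $J$ (the Obata connection). The holonomy foliations are therefore canonical, and the metric on each non-flat factor is independent of these choices up to scale.
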